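\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Bx}{\mathfrak{B}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Ql}{\mathbb{Q}_l}

\begin{document}

\title[Ternary forms in prime variables]{Ternary quadratic forms in prime variables over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood formula, with a power saving, for the representations of a polynomial by a ternary quadratic form over $\F_q[T]$ in prime variables. Here $q$ is fixed, odd and sufficiently large. In particular, every polynomial of large degree which is not a constant times a square is a sum of three squares of irreducible polynomials. We also obtain function field versions of the Liu--Sarnak conjecture on prime points of affine quadric surfaces. Waldspurger's formula and the Riemann hypothesis give the distribution of solutions in residue classes. The parity barrier is then overcome by a vanishing theorem for the cohomology of the variety of solutions with ordered roots. We prove it by restricting to a small linear section at infinity, at each point of which some transposition acts trivially on the local cohomology.
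\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quadratic forms in prime variables: History}

This paper is about the following question.

\emph{Which elements of $\mathbb{Z}$, or of $\F_q[T]$, are values of a given quadratic form at vectors with prime coordinates?}

Without the primality condition, three is the least number of variables for which there is a local to global principle for large integers. It is also the hardest case, since it requires a nontrivial bound for Fourier coefficients of forms of weight $3/2$.

\begin{thm}[Duke--Schulze-Pillot \cite{DSP}]
A positive definite integral ternary form represents every sufficiently large square-free integer that it represents over every $\mathbb{Z}_p$.
\end{thm}

For prime variables, the circle method handles diagonal forms in five variables (Hua \cite{Hua}) and generic forms in eight (Green \cite{Gr}). Three variables are expected to suffice. The classical instance is the conjecture that every large $n\equiv 3 \pmod{24}$ with $5\nmid n$ is a sum of three squares of primes. For indefinite ternary forms, Liu and Sarnak \cite{LS}, following \cite{BGS}, conjectured that $Q(x)=t$ has prime solutions in the absence of local obstructions. Automorphic forms and the sieve give almost primes.

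\begin{thm}[Blomer--Br\"udern \cite{BB}]
Every large $n\equiv 3\pmod{24}$ with $5\nmid n$ is a sum of squares of three integers with at most $521$ prime factors each.
\end{thm}

See \cite{SSZ} for recent work in this direction, and \cite{LS,LL} for indefinite forms. Such arguments use only the distribution of solutions in residue classes, so the parity barrier prevents them from producing primes.

We turn to $R=\F_q[T]$, with $q$ odd and fixed. Altu\u{g} and Tsimerman \cite{AT} proved a metaplectic Ramanujan bound over $\F_p[T]$. They deduced an effective form of the theorem of Duke and Schulze-Pillot for anisotropic forms, with a square-root error term. Even this leaves the parity barrier in place. Sawin and Shusterman \cite{SS1,SS2} broke that barrier for twin primes and for prime values of quadratic polynomials, when $q$ is a large enough power of the characteristic; see also \cite{GWX} for binary problems. Their method restricts the M\"obius function to additive families of polynomials. In our problem, for square-free $D$, the solutions of $Q(x)=D$ with given leading terms lie in a generalized Jacobian, which contains no affine lines. The circle method was applied to squares of irreducible polynomials by Car \cite{Car}. Its recent geometric refinement \cite{HL} asks for more variables than twice the degree, even without primality conditions.

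We now state our results. Let $k=\F_q(T)$, let $k_\infty=\F_q((T^{-1}))$ with ring of integers $\Oo_\infty$, and let $P$ denote a monic irreducible polynomial. Let $Q$ be a ternary quadratic form over $R$ with determinant $\Delta\neq0$.

\begin{definition*}
Nonzero linear forms $L_1,\dots,L_r$ over $R$ are \emph{admissible} if no two are proportional over $k$, and $Q$ is non-degenerate on each plane $L_i=0$.
\end{definition*}

For example, the three coordinates are admissible for any diagonal form. We consider nonzero $D\in R$ such that
\begin{equation}\label{star}
\text{some prime $P_0\nmid\Delta$ divides $D$ exactly to an odd power.}
\end{equation}
This excludes only finitely many square classes. Let $X_D$ be the surface $Q(x)=D$. For each place $v$, let $\sigma_v=|dx_1dx_2/(\partial Q/\partial x_3)|_v$ be the usual measure on $X_D(k_v)$, where $\Oo_v$ has volume $1$. The singular series is
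\[
\Sg(D)=\prod_P\Big(1-\frac1{|P|}\Big)^{-r}\sigma_P\{x\in X_D(\Oo_P): P\nmid L_1(x)\cdots L_r(x)\},
\]
with factors grouped by increasing degree. Put $\Lambda(f)=\deg P$ if $f$ is a unit times a positive power of $P$, and $\Lambda(f)=0$ otherwise.

\begin{thm}[Prime points on ternary quadrics]\label{main}
Let $r\geq1$ and let $q\geq 2^{10^6r^3}$ be odd. Let $L_1,\dots,L_r$ be admissible for $Q$, and let $\Bx\subset\Oo_\infty^3$ be compact and open. For all $n\geq1$ and all $D$ satisfying \eqref{star},
\[
\sum_{\substack{x\in R^3\cap T^n\Bx\\ Q(x)=D}}\ \prod_{i=1}^r\Lambda(L_i(x))
=q^2\,\sigma_\infty\big(X_D(k_\infty)\cap T^n\Bx\big)\,\Sg(D)+O\big(q^{(1-\delta)n}\big),
\]
where $\delta=1/(4000r^2)$. The implied constant depends only on $q$, $Q$, the $L_i$ and $\Bx$.
\end{thm}

The form may be isotropic or anisotropic, $D$ need not be square-free, and $q$ may be prime. The method does need $q$ to be large, and we have not tried to optimize the constants. In the first two corollaries the hypotheses on $q$ and the $L_i$ are as above. We call $D$ \emph{locally soluble} if $X_D(k_\infty)\neq\emptyset$ and no factor of $\Sg(D)$ vanishes.

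\begin{cor}[Local to global principle]\label{corLG}
If $D$ satisfies \eqref{star}, is locally soluble and has sufficiently large degree, then $Q(x)=D$ has a solution $x\in R^3$ with every $L_i(x)$ irreducible.
\end{cor}

\begin{cor}[Zariski density]\label{corLS}
Suppose $Q$ is isotropic over $k_\infty$. If $D$ satisfies \eqref{star} and is locally soluble, then the $x\in X_D(R)$ with every $L_i(x)$ irreducible are Zariski dense in $X_D$.
\end{cor}

\begin{cor}[Three squares of primes]\label{cor3}
Let $q\geq2^{27\cdot10^6}$ be odd. Every $D\in R$ of sufficiently large degree which is not a constant times a square is the sum of the squares of three irreducible polynomials of degree at most $\lceil\frac12\deg D\rceil$.
\end{cor}

To explain the proof, write
\begin{equation}\label{vonM}
\Lambda(f)=-\sum_{a}a\,M_a(f)\quad(f\ne0),\qquad M_a(f)=\sum_{\substack{g\mid f\ \mathrm{monic}\\ \deg g=a}}\mu(g).
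\end{equation}
The terms with small $a$ need a version of the theorem of \cite{AT} with polynomial dependence on the level. We obtain it from toric periods by a standard method (compare \cite{CU}).

The terms with large $a$ are the real problem. Following Hast--Matei \cite{HM} and Sawin \cite{Sa}, we relate them to the action of the symmetric group on the cohomology of a variety of ordered roots. In \cite{Sa} the variety is singular only in small dimension, even at infinity. Ours has a boundary with many components, which meet in codimension one. We therefore use a Lefschetz theorem which tolerates arbitrary singularities, and restrict to a small linear section of the boundary along which many pairs of roots collide. At each point of the section, one collision is independent of all the other singularities. The corresponding transposition acts trivially there, and this removes the sign character from many degrees of cohomology.

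In \S\ref{secprelim} we collect elementary estimates, and in \S\ref{seccong} we count solutions in residue classes. The vanishing theorem is proved in \S\ref{secgeom}, which can be read independently, and \S\ref{secmob} turns it into a bound for M\"obius sums. Theorem \ref{main} is proved in \S\ref{secproof}. Sums of three squares are worked out in \S\ref{secex}.

\section{Quadratic Forms Over Function Fields}\label{secprelim}

\subsection{Notation}
Let $B$ be the symmetric bilinear form with $B(x,x)=Q(x)$, and let $\|x\|_v=\max|x_i|_v$. Implied constants may depend on $q,Q,L_i,\Bx$ and on $\epsilon$, a small positive number which may change from line to line. We use the divisor bound freely.

Fix $h\geq1$ such that the coefficients of $Q$ and the $L_i$ have degree at most $h$, and $\Bx$ is a union of cosets of $T^{-h}\Oo_\infty^3$. We assume \eqref{star}. We also assume $\deg D\leq2n+h$, since otherwise the sum and the main term in Theorem \ref{main} both vanish. Let $\eta$ be the quadratic character of $K=k(\sqrt{-\Delta D})$. It is ramified at $P_0$.

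Choose primitive vectors $p_i,p_{ij}\in R^3$ such that $L_i$ is proportional to $B(p_i,\cdot)$ and $p_{ij}$ spans the line $L_i=L_j=0$. Admissibility gives $Q(p_i)\neq0$. Let $\mathcal V$ consist of the $p_i$ and of those $p_{ij}$ with $Q(p_{ij})\neq0$. Fix a nonzero $N_0\in R$ divisible by $\Delta\prod_{p\in\mathcal V}Q(p)$, such that the $L_i$ remain nonzero and pairwise independent modulo every $P\nmid N_0$.

\subsection{Local densities}

\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] If $\Omega\subset k_v^3\setminus\{0\}$ is compact and open, then $D\mapsto\sigma_v(X_D(k_v)\cap\Omega)$ is locally constant with compact support on $k_v$. Moreover $\sigma_v\{\|x\|_v\leq t\}\ll t$, uniformly in $v$ and $D$.
\item[(b)] If $P\nmid N_0D$, then $\sigma_P(X_D(\Oo_P))=1+\eta(P)|P|^{-1}$. The subset where $P\mid L_i(x)$ has measure $|P|^{-1}+O(|P|^{-2})$. Two such subsets meet in measure $O(|P|^{-2})$.
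\item[(c)] If $P\nmid N_0$ and $P\mid D$, then $\sigma_P(X_D(\Oo_P))=1+O(|P|^{-1})$, and the subset where $P\mid L_i(x)$ has measure $O(|P|^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim holds because $Q$ is a submersion away from $0$. For $P\nmid N_0$, each nonzero solution modulo $P$ lifts to a set of measure $|P|^{-2}$. So $\sigma_v\{\|x\|_v=1\}\ll1$ uniformly, and (a) follows by scaling. For (b) and (c), count points modulo $P$ on the quadric and on its sections by planes and lines. The vectors divisible by $P$ have measure $O(|P|^{-1})$ by (a).
\end{proof}

\subsection{Plane sections}

\begin{lemma}\label{plane}
For $p\in\mathcal V$ and $f\in R$, there are $O(q^{\epsilon n})$ points $x\in X_D(R)$ with $\deg x\leq n$ and $B(p,x)=f$.
\end{lemma}

\begin{proof}
The vector $y=Q(p)x-fp$ lies in the fixed non-degenerate binary lattice $p^\perp$, and $Q(y)=Q(p)(Q(p)D-f^2)$. If this is nonzero, factor the binary form over its splitting field and apply the divisor bound, noting that there are $O(n)$ units of degree $O(n)$. If it is zero, then $Q(p)D$ is a square. Since $-\Delta D$ is not a square, $p^\perp$ is then anisotropic, and $y=0$.
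\end{proof}

\subsection{Bounds for L-functions}
The following is a uniform version of the estimates in \cite[\S3]{AT}.

\begin{lemma}\label{lindelof}
Let $L(s)$ be the L-function of a unitary Hecke character, or the standard or adjoint L-function of a unitary cuspidal representation of $GL_2$, with conductor of degree at most $N$. Then $L(1/2)\ll q^{\epsilon N}$ and $1/L(1)\ll q^{\epsilon N}$. For a ramified character we also have $L(1)\ll q^{\epsilon N}$.
\end{lemma}

\begin{proof}
By the theorems of Weil, Drinfeld and Deligne (see \cite{De,La}), the local roots have absolute value at most $1$. Moreover $L(s)$ is a product of $O(N)$ factors $1-\alpha_jq^{1/2-s}$ with $|\alpha_j|=1$, and at most one factor $\zeta_k(s+it)$. The latter is harmless, and is absent for a ramified character. The Euler product gives $\sum_j\alpha_j^a\ll\min(N,q^{a/2})$. For $0<\rho<1$ we have $|1-\alpha_j|\leq\rho^{-1/2}|1-\rho\alpha_j|$, so
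\[
\sum_j\log|1-\alpha_j|\leq C N\log(1/\rho)+C\sum_{a\geq1}\rho^a\min(N,q^{a/2}).
\]
For $\rho$ close to $1$ this is at most $\epsilon N+O_\epsilon(1)$. Similarly $\sum_j\log|1-\alpha_jq^{-1/2}|\ll\sum_a\min(Nq^{-a/2},1)\ll\log(N+2)$.
\end{proof}

\section{Waldspurger's Formula and Congruence Conditions}\label{seccong}

\begin{prop}\label{typeI}
Let $\mm\in R$ be square-free. For each $P\mid\mm$ let $\Omega_P\subset\Oo_P^3$ be the inverse image of a subset of $(R/P)^3$ which is stable under nonzero scalars. Put $\Omega_P=\Oo_P^3$ for $P\nmid\mm$, and $\Omega_\infty=T^n\Bx$. The number of $x\in X_D(k)$ lying in every $\Omega_v$ is
\[
q^2\prod_v\sigma_v(X_D(k_v)\cap\Omega_v)+O\big(|\mm|^6q^{(1/2+\epsilon)n}\big).
\]
\end{prop}

\begin{proof}
By the Hasse--Minkowski theorem we may assume that there is a point $x_0\in X_D(k)$. Identify $k^3$ with the trace zero part of a quaternion algebra $\mathcal D$, so that $x^2=-\Delta Q(x)$. Then $G=SO_Q$ is $\mathcal D^\times$ modulo its centre. Enlarge $N_0$ so that $\Oo_P\oplus\Oo_P^3$ is a matrix ring over $\Oo_P$ for $P\nmid N_0$, and is the standard one if $\mathcal D=M_2(k)$. Put $D'=-\Delta D$. The stabilizer $H_x$ of $x\in X_D$ is a torus. Its nontrivial elements are the classes of $a+x$ with $a$ scalar, and it carries the invariant form $\omega=da/(a^2-D')$. Write $H=H_{x_0}$. Let $S$ consist of $\infty$ and the primes dividing $N_0D\mm$.

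Let $\A_k$ be the adele ring. Give $G(\A_k)$ and $H(\A_k)$ their Tamagawa measures, for which both automorphic quotients $[G]$ and $[H]$ have volume $2$ (see \cite{We}). The measure on $H(\A_k)$ is $qL^S(1,\eta)^{-1}\prod_{v\in S}|\omega|_v$ times the measure outside $S$ giving the maximal compact subgroup volume $1$. The quotient measure on $X_D(\A_k)=H(\A_k)\backslash G(\A_k)$ is $q^2\prod_v\sigma_v$. Here we use that the Euler product of $L(1,\eta)$, grouped by degree, converges.

Let $\Phi$ be the characteristic function of $\prod\Omega_v$, and put
\[
F(g)=\sum_{x\in X_D(k)}\Phi(g^{-1}x).
\]
We want $F(1)$. Since $[H]$ is compact, $F$ has compact support on $[G]$. It is invariant under the group $U$ of elements which preserve every $\Oo_v^3$ and act trivially modulo $\mm$ and, at infinity, modulo $T^{-h}$. We expand $F$ spectrally. For an automorphic form $\phi$, unfolding gives
\begin{equation}\label{unfold}
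\int_{[G]}F\phi=\int_{H(\A_k)\backslash G(\A_k)}\Phi(g^{-1}x_0)\,\mathcal P(g\phi)\,dg,\qquad\mathcal P(\phi)=\int_{[H]}\phi.
\end{equation}

\textbf{Characters.} The constant function gives the main term. The only other character with nonzero period is $\eta$ composed with the spinor norm. For it, the factor of \eqref{unfold} at $P_0$ vanishes. Indeed, by \eqref{star} each $x\in X_D(\Oo_{P_0})$ is $P_0^jx'$, where $x'$ spans an isotropic line modulo $P_0$. The $x$ with given $j$ and given line form a set on which $\Phi_{P_0}$ is constant. This set is preserved by the stabilizer of the line in $SO_Q(\Oo_{P_0})$. That stabilizer has all units among its spinor norms, and $\eta$ is ramified at $P_0$.

\textbf{Cusp forms.} Let $\phi$ be a $U$-invariant unit vector in an infinite dimensional cuspidal representation $\pi$. Let $x=g^{-1}x_0$ lie in the support of $\Phi$. All data are unramified outside $S$. Waldspurger's formula, proved over function fields of odd characteristic in \cite[Theorem 0.1]{CW}, then reads
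\[
|\mathcal P(g\phi)|^2=c\,\frac{\zeta_k^S(2)L^S(\frac12,\pi)L^S(\frac12,\pi\otimes\eta)}{L^S(1,\pi,\mathrm{Ad})L^S(1,\eta)^2}\int_{H_x(k_S)}\langle\pi(t)\phi,\phi\rangle\,|\omega|,
\]
where $c$ depends only on $q$. By Lemma \ref{lindelof},
\begin{equation}\label{period}
|\mathcal P(g\phi)|^2\ll(q^n|\mm|)^\epsilon\int_{H_x(k_S)}|\langle\pi(t)\phi,\phi\rangle|\,|\omega|.
\end{equation}

\textbf{Eisenstein series.} These occur only if $\mathcal D=M_2(k)$. Take $x_0=\left(\begin{smallmatrix}0&D'\\1&0\end{smallmatrix}\right)$. For $v\notin S$ the group $G(\Oo_v)$ is transitive on $X_D(\Oo_v)$, so we may take $g_v=1$. Let $\phi$ be the Eisenstein series of a $U$-invariant unit vector $f$ induced from a unitary character $\chi$. Since $H(k)$ acts simply transitively on $\mathbb P^1(k)$, the period unfolds to a Tate integral for $K$, and
\[
\mathcal P(g\phi)=q\,\frac{L^S(\frac12,\chi)L^S(\frac12,\chi\eta)}{L^S(1,\chi^2)L^S(1,\eta)}\int_{H(k_S)}f(tg)\,|\omega|.
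\]
We have $a+x_0=\left(\begin{smallmatrix}a^2-D'&a\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}0&-1\\1&a\end{smallmatrix}\right)$. Hence $\int_{H(k_v)}f_1\overline{f_2}\,|\omega|$ is the usual invariant inner product on the induced representation, up to a factor between $1$ and $2$. For this inner product, the squared modulus of the last integral is $\int_{H(k_S)}\langle tgf,gf\rangle|\omega|$. So \eqref{period} holds here too, with the matrix coefficient of $f$.

\textbf{Local integrals.} All these representations are tempered, the cuspidal ones by Drinfeld's theorem \cite{La}. By \cite[Theorem 2]{CHH}, the matrix coefficient is $O(|\mm|^3)$ times the product of the Harish-Chandra functions $\Xi_v$, and
\[
\Xi_v(a+x)\ll\big(|a^2-D'|_v/\max(|a|_v,\|x\|_v)^2\big)^{1/2-\epsilon}.
\]
Scale to $\|x\|_v=1$, and split the integral over $a$ at $|a|_v=|D'|_v^{1/2}$ and $|a|_v=1$. This gives
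\[
\int_{H_x(k_v)}\Xi_v\,|\omega|\ll\|x\|_v^{-1}\big(\|x\|_v^2/|D|_v\big)^\epsilon.
\]
By Lemma \ref{local}(a), the integral of $\|x\|_v^{-1/2}$ over $X_D(k_v)\cap\Omega_v$ is $O(1)$ for finite $v$, and $O(q^{n/2})$ for $v=\infty$. So \eqref{unfold} is $O(|\mm|^{3/2+\epsilon}q^{(1/2+\epsilon)n})$.

\textbf{Summation.} The $U$-invariant cusp forms are supported on $O(|\mm|^3(1+\deg\mm))$ double cosets, by reduction theory \cite{Ha}. The continuous spectrum consists of $O(|\mm|)$ circles, each of multiplicity $O(|\mm|^3)$. So the total spectral measure is $O(|\mm|^4)$. By Bessel's inequality, the spectral integral of $|\phi(1)|^2$ is at most $\#(G(k)\cap U)/\mathrm{vol}(U)\ll|\mm|^3$. Cauchy--Schwarz now gives the error term.
\end{proof}

\section{Cohomology of the Variety of Ordered Roots}\label{secgeom}

\subsection{The vanishing theorem}
This section has its own notation. We work over $\kappa=\overline{\F}_q$, with cohomology in $\Ql$ for a prime $l\nmid q$. Here $Q$ is a non-degenerate quadratic form on $\kappa^3$, with bilinear form $B$, and $v\in\kappa^3$ has $Q(v)=1$. A vector $p$ is \emph{transverse} if $Q(p)\neq0$ and $B(p,v)^2\neq Q(p)Q(v)$. Fix positive integers with
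\[
m=7rd,\qquad\beta=18r^2d,\qquad n\geq300r^2d,\qquad h\leq d.
\]
Let $L_1,\dots,L_r$ be linear forms with coefficients in $\kappa[T]$ of degree at most $h$, and let $\ell_i$ be the coefficient of $T^h$ in $L_i$. We assume:
\begin{itemize}
\item[(G)] The $\ell_i$ are pairwise independent, $\ell_i(v)\neq0$, and $\ell_i=B(p_i,\cdot)$ with $p_i$ transverse. Each line $\ell_i=\ell_j=0$ is isotropic or is spanned by a transverse vector.
\end{itemize}
Let $D\in\kappa[T]$ be monic of degree $2n$. Let $G$ and $\pp$ be monic of degree at most $d$, and let $\Omega$ be a closed subvariety of $(\kappa[T]/\pp)^3$. Put
\[
V_D=\{x\in\kappa[T]^3:\ \deg(x-vT^n)<n,\ Q(x)=D\}.
\]
Let $\widetilde V$ be the variety of $(x,(\theta_{ia}))$ with $x\in V_D$, $x\bmod\pp\in\Omega$, and
\[
L_i(x)=\ell_i(v)\,G\prod_{a=1}^{n+h-\deg G}(T-\theta_{ia})\qquad(1\leq i\leq r).
\]
For $1\le a\leq m$ let $\tau_a$ exchange $\theta_{1,2a-1}$ and $\theta_{1,2a}$. A superscript $\sgn$ denotes the subspace on which every $\tau_a$ acts by $-1$.

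\begin{thm}\label{vanishing}
$H^i_c(\widetilde V)^{\sgn}=0$ for $i>2n-d$.
\end{thm}

Write $V_0=V_{T^{2n}}$. The following lemma shows that $\dim\widetilde V\leq n$, and will also bound the dimensions of subsets of $V_0$.

\begin{lemma}\label{finite}
If $p$ is transverse, then $x\mapsto B(p,x)$ has finite fibres on $V_D$. On $V_0$, the fibre over $B(p,v)T^n$ is the point $vT^n$.
\end{lemma}

\begin{proof}
Write $Q=B(p,\cdot)^2/Q(p)+\alpha_1\alpha_2$ with linear forms $\alpha_i$. Then $\alpha_1(v)\alpha_2(v)\neq0$. So $\alpha_1(x)$ and $\alpha_2(x)$ have degree $n$ and known leading coefficients, and $B(p,x)$ determines their product.
\end{proof}

\subsection{A Lefschetz argument}
For a polynomial $f$ of degree $e$ put $f_\lambda=\lambda^ef(T/\lambda)$. Define $L_{i,\lambda}$ in the same way, with $e=h$. Let $\mathcal C$ be the scheme of $(\lambda,x,\theta)$ with $\deg(x-vT^n)<n$ and
\[
Q(x)=D_\lambda,\qquad L_{i,\lambda}(x)=\ell_i(v)\,G_\lambda\prod_a(T-\theta_{ia}).
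\]
Give $\lambda$ and the $\theta_{ia}$ weight $1$, and the coefficient of $T^{n-b}$ in $x$ weight $b$. Then $\mathcal C$ is a cone. By Lemma \ref{finite}, its vertex $o$ is the only common zero of $\lambda$ and the $\theta_{ia}$. Hence $\overline V=(\mathcal C\setminus o)/\mathbb G_m$ is finite over the projective space with coordinates $\lambda,\theta_{ia}$, and $\mathcal C\setminus o\to\overline V$ is a $\mathbb G_m$-torsor.

Setting $\lambda=1$ gives an immersion $\iota:\widetilde V\to\overline V$. The inverse image $\mathcal C^\circ\subset\mathcal C$ of $\widetilde V$ is defined by
\begin{equation}\label{open}
\lambda\neq0,\qquad\lambda^{-n}x(\lambda T)\bmod\pp\in\Omega.
\end{equation}
This is a condition on $\lambda$ and $x\bmod\pp_\lambda$. Put $\mathcal F=R\iota_*\omega_{\widetilde V}$, where $\omega$ is the dualizing complex.

Let $Y\subset\mathcal C$ be defined by the $m+1$ equations
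\[
\lambda=0,\qquad\theta_{1,2a-1}=\theta_{1,2a}\quad(1\leq a\leq m).
\]
Write $t_a$ for the common value of the $a$th pair. The cone $Y$ is finite over $V_0$, and is fixed pointwise by the $\tau_a$. On it we have $L_{i,0}(x)=T^h\ell_i(x)$. Call a subset of $Y$ or $V_0$ \emph{small} if it lies in a closed cone of dimension at most $n-m-d$. Every exceptional set constructed below is constructible and stable under $\mathbb G_m$, so only its dimension needs checking.

\begin{prop}\label{key}
For every $z\in Y$ outside a small set, some $\tau_a$ acts trivially on the stalk cohomology of $\mathcal F$ at the image of $z$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{vanishing}, assuming Proposition \ref{key}]
Choose $n-m-d$ linear forms in the $\theta_{ia}$ whose only common zero on the exceptional cone is $o$. Together with the equations of $Y$, they define a closed set $Z\subset\overline V$. By Proposition \ref{key}, the cohomology sheaves of $\mathcal F|_Z$ have no $\sgn$ part. Hence $H^*(Z,\mathcal F)^{\sgn}=0$.

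Since $\dim\widetilde V\leq n$, we have $\omega_{\widetilde V}\in{}^pD^{\geq-n}$. The functor $R\iota_*$ is left exact for the perverse $t$-structure, so $\mathcal F\in{}^pD^{\geq-n}$. By Artin's vanishing theorem \cite[\S4.1]{BBD}, $H^i_c(U,\mathcal F)=0$ for $i<-n$ on every affine open $U$. The complement of $Z$ is a union of $n-d+1$ affine open sets. Mayer--Vietoris therefore gives
\[
H^i_c(\overline V\setminus Z,\mathcal F)=0\qquad(i<-2n+d).
\]
So $H^i(\overline V,\mathcal F)^{\sgn}=0$ in this range. Finally, $H^i(\overline V,\mathcal F)=H^i(\widetilde V,\omega)$ is dual to $H_c^{-i}(\widetilde V)$.
\end{proof}

The rest of the section proves Proposition \ref{key}, by means of the following criterion.

\begin{lemma}\label{stalk}
Let $z\in Y\setminus o$ and $\tau=\tau_a$. Let $\mathcal U$ be a $\tau$-equivariant \'etale neighbourhood of $z$ in $\mathcal C\setminus o$, with base point fixed by $\tau$. Suppose there is a smooth morphism $g:\mathcal U\to W$ with $g\tau=g$, such that the inverse image of $\mathcal C^\circ$ is $g^{-1}(W^\circ)$ for some locally closed $W^\circ\subset W$. Then $\tau$ acts trivially on the stalk cohomology of $\mathcal F$ at the image of $z$.
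\end{lemma}

\begin{proof}
Apply smooth base change to $\mathcal U\to\overline V$ and to $g$. Up to shift and twist, the pullback of $\mathcal F$ to $\mathcal U$ is the pullback under $g$ of the direct image of $\omega_{W^\circ}$ on $W$. This identification is canonical, so it commutes with $\tau$. Since $\tau$ fixes the base point and acts trivially on $W$, the claim follows.
\end{proof}

Note that $W$ may be arbitrarily singular.

\subsection{Finding an isolated double root}

\begin{lemma}\label{pair}
Outside a small set, every $z=(0,x,\theta)\in Y$ has the following properties.
\begin{itemize}
\item[(i)] Each $\ell_i(x)$ has more than $n-m-d$ distinct nonzero roots.
\item[(ii)] Some $t_a$ is nonzero, has multiplicity exactly $2$ in $\ell_1(x)$, and is not a multiple root of any $\ell_i(x)$ with $i\neq1$.
\end{itemize}
\end{lemma}

\begin{proof}
The failure of (i) is small by Lemma \ref{finite}, so assume (i). Let $m_0$ count the $a$ with $t_a=0$. Among the other $a$, let $m_1$ count those for which $t_a$ has multiplicity at least $3$ in $\ell_1(x)$, and let $m_2$ count the rest. The order of $\ell_1(x)$ at $0$ is at least $2m_0-h$. A nonzero root of multiplicity $e\geq3$ which contains $c$ of the pairs has $e-1\geq3c/2$. So (i) gives
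\[
2m_0-h+\tfrac32m_1+m_2<m+d.
\]
Hence $m_0+m_1<4d$ and $m_2>m-4d\geq3rd$.

Suppose (ii) fails, and put $y=x/T^n$, so that $Q(y)=1$. Each of these $m_2$ distinct points $t$ is a multiple zero of $\ell_1(y)$ and of $\ell_i(y)$ for some $i\neq1$. The line $\ell_1=\ell_i=0$ contains $y(t)$. Thus $y(t)=\pm p_{1i}$, where $p_{1i}$ is a fixed vector on that line with $Q(p_{1i})=1$. The derivative $y'(t)$ lies on the same line and is orthogonal to $y(t)$. Therefore $y'(t)=0$.

Choose an $i$ which occurs for at least $m_2/r$ of the points, and put $\ell=B(p_{1i},\cdot)$. At all $m_2$ points, $\ell(y)-\ell(y(t))$ vanishes to order at least $2$, and $\ell(y(t))$ lies in a fixed finite set. At those belonging to $i$ the order is at least $4$, because
\[
Q(y\mp p_{1i})=2\mp2\ell(y).
\]
For given points $t$ and values $\ell(y(t))$, these are at most $4m\leq n$ interpolation conditions on the $n$ lower coefficients of $\ell(x)$, so they are independent. There are at least $2m_2+2m_2/r$ of them. Let the points vary, and apply Lemma \ref{finite} to $p_{1i}$, which is transverse by (G). We find that $x$ lies in a set of dimension at most $n-m_2-2m_2/r\leq n-m-2d$.
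\end{proof}

\subsection{Local coordinates}
Fix $z$ as in Lemma \ref{pair}. Write $t=t_a$ for the root in (ii), $\theta',\theta''$ for the corresponding pair of coordinates, and $\tau=\tau_a$. We shall record all the other singularities at $z$ by the class of $x$ modulo a polynomial $M$ of small degree. This is in the spirit of Drinfeld's finite dimensional models for arc spaces \cite{Dr}.

Let $I$ be the set of indices $(i,b)$, other than the chosen pair, for which $\theta_{ib}(z)$ is a multiple root of $T^h\ell_i(x)$. Put
\[
R_i=G_\lambda\prod_{b:\,(i,b)\in I}(T-\theta_{ib}),\qquad M=\pp_\lambda R_1\cdots R_r.
\]
At $z$ we have $M(t)\neq0$. By (i), the roots of $\ell_i(x)$ which are zero or multiple have total multiplicity less than $2(m+d)$. So
\[
\deg M\leq d+r(h+2m+2d)\leq\beta.
\]
The remaining roots are simple at $z$. Hence $\mathcal C$ is \'etale at $z$ over the scheme of $(\lambda,x,\theta_I,\theta',\theta'')$ with $Q(x)=D_\lambda$ and
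\begin{equation}\label{divis}
R_i\mid L_{i,\lambda}(x)\quad(1\le i\le r),\qquad(T-\theta')(T-\theta'')\mid L_{1,\lambda}(x).
\end{equation}

At $z$ write $x=T^jx^\circ$ with $x^\circ(0)\neq0$. Then $j\leq\beta$ by (i), and $x^\circ$ vanishes nowhere. Every isotropic line not orthogonal to $v$ gives coordinates $(u,s,w)$ on $\kappa^3$ with
\[
Q=s^2+uw,\qquad v=(1,0,1),
\]
in which $u$ is the pairing with a vector of that line. A nonzero vector is orthogonal to at most two isotropic lines. So, from a finite list of such coordinate systems fixed independently of $z$, we can choose one in which $u(x^\circ)$ vanishes neither at $0$ nor at any root of any $\ell_i(x)$.

We write $x=(u,s,w)$. Thus $u$ is monic of degree $n$, $\deg s<n$, and the equation $Q(x)=D_\lambda$ amounts to $s^2\equiv D_\lambda\pmod u$. These are the Jacobi--Mumford coordinates \cite{Mu}. At $z$ there is a factorization into pairwise coprime monic polynomials
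\[
u=T^ju_+u_-,\qquad s\equiv\pm T^n\pmod{u_\pm}.
\]
Replacing $s$ by $-s$ if necessary, assume $\deg u_-\leq\deg u_+$. Call $z$ \emph{balanced} if $\deg u_->\beta$. At $z$ put
\[
(u_1,u_2)=\begin{cases}(T^j,\ u_+u_-)&\text{if $z$ is balanced,}\\ (T^ju_-,\ u_+)&\text{otherwise.}\end{cases}
\]
In both cases $\deg u_1\leq2\beta$, and $u_2$ is prime to $TMu_1$.

Let $\mathcal A$ be the scheme of $(\lambda,x,\theta_I,u_1,u_2)$ with $Q(x)=D_\lambda$ and $u=u_1u_2$, where $u_1,u_2$ are monic of these degrees and $\theta_I$ is unconstrained. We work near the point defined by $z$, where adjoining the factorization is \'etale. Write
\[
s=s_1+u_1\varphi,\qquad\deg s_1<\deg u_1,\qquad\deg\varphi<\deg u_2.
\]
Let $\mathcal B$ be the scheme of $(\lambda,\theta_I,u_1,s_1)$ with $s_1^2\equiv D_\lambda\pmod{u_1}$. Given a point of $\mathcal B$ and $u_2$, it remains only to choose a square root of the unit $D_\lambda$ modulo $u_2$, and this choice is \'etale. So $\mathcal A\to\mathcal B$ is smooth at $z$. The tangent space $\mathcal T$ to its fibre is identified with the space of polynomials $\dot u_2$ of degree less than $\deg u_2$. Since
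\[
w=\big((D_\lambda-s_1^2)/u_1-2s_1\varphi-u_1\varphi^2\big)/u_2,
\]
we also see that
\begin{equation}\label{xmodM}
\text{$x\bmod M$ is a regular function of the point of $\mathcal B$ and of $(u_2,\varphi)\bmod M$.}
\end{equation}

\begin{lemma}\label{adequate}
Suppose there are regular functions $\psi_1,\dots,\psi_c$ near $z$ on $\mathcal A$ such that:
\begin{itemize}
\item[(a)] $x\bmod M$ is a regular function of the point of $\mathcal B$ and of $\psi_1,\dots,\psi_c$;
\item[(b)] $d\psi_1,\dots,d\psi_c$ and $\dot x\mapsto\ell_1(\dot x(t))$ are linearly independent on $\mathcal T$.
\end{itemize}
Then Lemma \ref{stalk} applies to $z$ and $\tau$.
\end{lemma}

\begin{proof}
Consider the map $\mathcal A\times\A^2\to\mathcal B\times\A^c\times\A^2$ whose last component is the remainder of $L_{1,\lambda}(x)$ modulo $(T-\theta')(T-\theta'')$. Both sides are smooth over $\mathcal B$. At $z$ write $T^h\ell_1(x)=(T-t)^2f$, so that $f(t)\neq0$. The relative differential of the remainder is
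\[
T^h\ell_1(\dot x)+(\dot\theta'+\dot\theta'')(T-t)f\pmod{(T-t)^2}.
\]
By (b), the relative differential of the whole map is surjective. So the map is smooth at $z$.

By (a), the conditions $R_i\mid L_{i,\lambda}(x)$ define a closed subscheme $W$ of an open subset of $\mathcal B\times\A^c$. Likewise \eqref{open} defines $W^\circ\subset W$. Let $\mathcal U_1$ be the inverse image of $W\times\{0\}$. Near $z$ it is smooth over $W$ and \'etale over the scheme \eqref{divis}. The fibre product of $\mathcal U_1$ and $\mathcal C$ over that scheme gives the required neighbourhood $\mathcal U$. Its map to $W$ does not involve $\theta'$ or $\theta''$, so it is $\tau$-invariant.
\end{proof}

It remains to construct the $\psi_i$ for all $z$ outside a small set.

\subsection{The balanced case}
Take the $\psi_i$ to be the coefficients of $u_2$ and $\varphi$ modulo $M$. Then (a) is \eqref{xmodM}.

On the fibre through $z$ we have $x=T^jx^\circ$, where $x^\circ$ has degree $n^\circ=n-j$ and has first two coordinates $u_2,\varphi$. So $\mathcal T$ is the space of $\dot x^\circ$ of degree less than $n^\circ$ with $B(x^\circ,\dot x^\circ)=0$. The map $B(x^\circ,\cdot):\Oo^3\to\Oo(n^\circ)$ on $\mathbb P^1$ is surjective. Its kernel is therefore $\Oo(-e)\oplus\Oo(e-n^\circ)$ for some $e\leq n^\circ/2$, and
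\[
\mathcal T=H^0\big(\mathbb P^1,\Oo(n^\circ-e-1)\oplus\Oo(e-1)\big).
\]

Suppose $e>\beta$. Then $\mathcal T$ surjects onto the space of vectors modulo $M\cdot(T-t)$ which are orthogonal to $x^\circ$. Modulo $M$, the first two coordinates of such a vector are arbitrary, because $u_2$ is a unit. At $t$, the form $\ell_1$ is nonzero on $x(t)^\perp$, because $\ell_1(x(t))=0$ while $Q(x(t))\neq0$. This proves (b).

Suppose $e\leq\beta$. Then $x$ is orthogonal to some nonzero $y\in\kappa[T]^3$ of degree at most $\beta$. The two isotropic lines of $x^\perp$ over $\kappa(T)$ are spanned by
\begin{equation}\label{ruling}
(1,f,-f^2),\qquad f=(s\mp T^n)/u.
\end{equation}
The denominator of $f$ is divisible by $u_\mp$, which has degree greater than $\beta$. So $y$ lies on neither line, and $Q(y)\neq0$.

Fix such a $y$. Over a finite extension of $\kappa(T)$, the form on $y^\perp$ is a product $\alpha_1\alpha_2$ of independent linear forms. For $x\in V_0\cap y^\perp$, the functions $\alpha_i(x)$ have bounded poles and product $T^{2n}$. So their divisors have finitely many possibilities, and these $x$ lie in finitely many $\kappa$-planes. Letting $y$ vary gives a set of dimension at most $3\beta+5$, which is small.

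\subsection{The unbalanced case}
Unbalanced points are dense in some components of $V_0$, and the previous functions need not have independent differentials there. We replace them by suitable combinations divided by powers of $\lambda$.

Let $\sqrt D=T^n+\cdots\in\kappa((T^{-1}))$. Consider the span in $T^{-1}\kappa[[T^{-1}]]$ of the fractional parts of $T^b\sqrt D$, for $0\leq b<\beta$. It has a basis
\[
\rho_e=T^{-e}+\text{lower terms}\qquad(e\in\mathcal E),
\]
indexed by a set $\mathcal E$ of at most $\beta$ positive integers. If $D$ is a square, then $\mathcal E$ is empty. Otherwise write $\rho_e=g_1\sqrt D-g_2$ with polynomials $g_i$ and $\deg g_1<\beta$. Then $\rho_e\cdot(g_1\sqrt D+g_2)$ is a nonzero polynomial, so
\begin{equation}\label{ebound}
e\leq n+\beta.
\end{equation}

\textbf{The functions.} Put $\rho_{e,\lambda}=\lambda^{-e}\rho_e(T/\lambda)\in\kappa[T^{-1}][[\lambda]]$. We claim that its class modulo $u_2$ is regular near $z$.

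Let $\Oo_z$ be the local ring at $z$ of the smooth variety of triples $(\lambda,u_2,s\bmod u_2)$ with $s^2\equiv D_\lambda$. In $\widehat\Oo_z[T]/(u_2)$ the element $T$ is invertible, so our series converge. By Hensel's lemma, $s=\lambda^n\sqrt D(T/\lambda)$ in this ring, since both sides are $T^n$ at $z$. Thus a power of $\lambda$ times $\rho_{e,\lambda}$ is a polynomial in $\lambda,T,s$, and so lies in $\Oo_z[T]/(u_2)$. As $\widehat\Oo_z$ is a domain which is faithfully flat over $\Oo_z$, the element $\rho_{e,\lambda}$ itself lies there. This proves the claim.

For a class $f$ modulo $u_2$ put
\[
\mathcal R[f]=\Res_{u_2}\frac{f\,dT}{Mu_1u_2},
\]
where $\Res_g$ is the total residue along the monic polynomial $g$. For coprime monic denominators, such residues are defined over any base by partial fractions, and the residue theorem holds. We take as our functions the coefficients of $u_2\bmod Mu_1$, together with
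\[
\psi_e=\mathcal R[\rho_{e,\lambda}]\qquad(e\in\mathcal E).
\]

\textbf{Verification of (a).} For $0\le b<\deg M$, the residue theorem gives
\[
\Res_M\frac{T^b\varphi\,dT}{Mu_2}=-\mathcal R[T^b(s-s_1)].
\]
The left sides determine $\varphi/u_2$ modulo $M$. By the definition of the $\rho_e$, the class of $T^b(s-s_1)$ modulo $u_2$ is a $\kappa[\lambda]$-combination of the $\rho_{e,\lambda}$, plus a polynomial $f$ of degree less than $n+\deg M$ whose coefficients are regular on $\mathcal B$. For such an $f$, the quantity $\mathcal R[f]$ is the coefficient of $T^{n+\deg M-1}$ in $f$, minus a residue along $Mu_1$. So it depends only on the point of $\mathcal B$ and on $u_2\bmod Mu_1$. Now (a) follows from \eqref{xmodM}.

\textbf{Verification of (b).} The differential of $u_2\bmod Mu_1$ is surjective on $\mathcal T$. Its kernel consists of the
\[
\dot u_2=Mu_1y,\qquad\deg y<N:=n-2\deg u_1-\deg M,
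\]
and $N\geq n-5\beta$. We compute the remaining functionals on this kernel.

On the fibre we have $\lambda=0$, so $\rho_{e,\lambda}=T^{-e}$. Pass to the residues at the other poles and differentiate. This gives
\[
d\psi_e=\Res_{T=0}\frac{T^{-e}y\,dT}{u_2^2}.
\]

Next, on the fibre, $(s-T^n)/u_2$ is a polynomial with leading term $-T^{\deg u_1}$, and it is congruent to $(s_1-T^n)/u_2$ modulo $u_1$. So $f=(s-T^n)/u$ depends only on $u_2\bmod u_1$, and $\dot f=0$. From $s=T^n+fu$ and $w=-f(s+T^n)$ we obtain
\[
\dot x=Mu_1^2\,y\cdot(1,f,-f^2).
\]
At $t$ we have $M(t)u(t)\neq0$. By \eqref{ruling}, the vector $(1,f(t),-f(t)^2)$ is isotropic and orthogonal to $x(t)$. If $\ell_1$ killed it, then it would span the plane $\ker\ell_1$ together with $x(t)$, and would lie in the radical of that plane. This contradicts $Q(p_1)\neq0$. Hence $\ell_1(\dot x(t))$ is a nonzero multiple of $y(t)$.

Suppose (b) fails. Then there is a nonzero $g=\sum_{e\in\mathcal E}c_eT^{-e}$ with
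\[
\Res_{T=0}\frac{g\cdot(T-t)\,T^b\,dT}{u_2^2}=0\qquad(0\leq b\leq N-2).
\]
Let $e_0$ be the order of the pole of $g$. The series $g\cdot(T-t)/u_2^2$ has a pole of order $e_0$ at $0$, and has no terms $T^{-1},\dots,T^{1-N}$. Hence $e_0\geq N$, and
\[
T^{e_0}g\cdot(T-t)\equiv g_0\,u_2^2\pmod{T^{e_0}}
\]
for a polynomial $g_0$ with $g_0(0)\neq0$ and $\deg g_0\leq e_0-N$. By \eqref{ebound}, $\deg g_0\leq6\beta$.

The data $g,t,g_0$ determine $u_2\bmod T^{e_0}$ up to sign, and $u_2$ has at most $n-e_0\leq5\beta$ further coefficients. Also $j,u_-,u_+$ determine $x$. Counting the parameters in $u_-$, $g$, $t$, $g_0$ and the rest of $u_2$, we see that $x$ lies in a set of dimension at most
\[
\beta+\beta+1+(6\beta+1)+5\beta\leq15\beta\leq n-m-d.
\]
There are finitely many coordinate systems and degrees to consider, so these $z$ form a small set. This completes the proof of Proposition \ref{key}, and with it that of Theorem \ref{vanishing}. \qed

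\section{Cancellation in M\"obius Sums}\label{secmob}

We return to the notation of \S\ref{secprelim}. Let $n$ be large, and put
\[
d=\lfloor n/(300r^2)\rfloor,\qquad m=7rd.
\]
Choose a prime $P_1\nmid N_0D$ of degree $\lfloor d/10\rfloor$. One exists because $D$ has $O(n)$ prime factors.

\begin{definition*}
A \emph{class} is the set of $x\in X_D(R)$ of degree at most $n$ with a given residue modulo $P_1$ and given coefficients of $T^n,\dots,T^{n-h+1}$. It is \emph{generic} if, modulo $P_1$, we have $L_i(x)\not\equiv0$ for all $i$ and $B(p,x)^2\not\equiv Q(p)D$ for all $p\in\mathcal V$.
\end{definition*}

\begin{prop}\label{mobius}
If $\max a_i\geq2m$, then the sum of $\prod_iM_{a_i}(L_i(x))$ over a generic class is $O(21^{19rn}q^{n-d/2})$.
\end{prop}

\begin{proof}
We may assume that the class is nonempty, that $a_1\geq2m$, and that every $a_i\leq n+h$. The class is the set of $\F_q$-points of a variety $\mathcal Y$. Let $S_\nu$ be the corresponding sum over $\mathcal Y(\F_{q^\nu})$, formed with the M\"obius function of $\F_{q^\nu}[T]$. We first bound the growth of $S_\nu$, and then the number of Frobenius eigenvalues occurring in it.

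\textbf{Reduction to a constant form.} Regard $L_i(x)$ as a nonzero section of $\Oo(n+h)$ on $\mathbb P^1$. Let $\pi:\widetilde{\mathcal Y}\to\mathcal Y$ be the finite cover which orders the zeros of each of these sections. It carries an action of $\Sigma=(S_{n+h})^r$. We claim that over $\kappa$ it is one of the varieties $\widetilde V$.

By Tsen's theorem, $Q$ is isotropic over $\kappa(T)$. So there are a constant form $Q_0$, a matrix $E$ over $\kappa[T]$ and a nonzero $\rho\in\kappa[T]$ with $Q_0(Ex)=\rho\,Q(x)$. These depend only on $Q$. Let $h_1$ bound the degrees of the entries of $E$, and put $n'=n+h_1$. Regard $x'=Ex$ as a section of $\Oo(n')^3$, and $G=\det E$ as a section of $\Oo(3h_1)$. Then
\[
Q_0(x')=\rho D,\qquad L_i(\mathrm{adj}(E)x')=G\,L_i(x).
\]
The requirement that $x'$ come from an $x$ with the prescribed residue and top coefficients is an affine linear condition on $x'$ modulo the divisor $(G)+(P_1)+h\infty$.

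Let $t_1$ be a root of $P_1$. For large $n$ it is not a zero of $\rho DG$. Move $t_1$ to $\infty$ by an automorphism of $\mathbb P^1_\kappa$, and rescale so that $\rho D$ and $G$ become monic. The condition at $t_1$ now fixes the leading vector of $x'$. The other conditions have a modulus $\pp$ of degree at most $d$. The new linear forms have coefficients of degree at most $h+2h_1\leq d$. Hypothesis (G) is invariant under similarities, and it holds because the class is generic and $P_1\nmid N_0$. This proves the claim. By Theorem \ref{vanishing},
\begin{equation}\label{vanY}
H^i_c(\widetilde{\mathcal Y}_\kappa)^{\sgn}=0\qquad(i>2n'-d).
\end{equation}

\textbf{Growth of $S_\nu$.} For a nonzero section $f$ define $M_a^*(f)$ by
\[
\sum_aM_a^*(f)z^a=\prod_{\mathfrak q}(1-z^{\deg\mathfrak q}),
\]
where $\mathfrak q$ runs over the closed points of $\mathbb P^1$ at which $f$ vanishes. If $f(\infty)\neq0$ then $M_a(f)=M_a^*(f)$. Otherwise $M_a(f)=-\sum_{b>a}M_b^*(f)$. For $f=L_i(x)$, the class determines which case occurs. So $S_\nu$ is a signed sum of sums of products $\prod_iM^*_{b_i}(L_i(x))$ with $b_1\geq2m$.

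Let $\varrho$ be the representation $\boxtimes_i\bigwedge^{b_i}\Ql^{n+h}$ of $\Sigma$. The stalk of $(\pi_*\Ql\otimes\varrho)^\Sigma$ at $x$ is $\bigotimes_i\bigwedge^{b_i}\Ql^{Z_i}$, where $Z_i$ is the set of distinct zeros of $L_i(x)$. This holds because $\bigwedge^b\Ql^e$ has no $S_e$-invariants for $b\geq2$. The trace of Frobenius on the stalk is therefore $\prod_i(-1)^{b_i}M_{b_i}^*(L_i(x))$.

The compactly supported cohomology of this sheaf is $(H_c^i(\widetilde{\mathcal Y}_\kappa)\otimes\varrho)^\Sigma$. The representation $\bigwedge^{b_1}\Ql^{n+h}$ is induced from the character $\sgn\boxtimes1$ of $S_{b_1}\times S_{n+h-b_1}$, and $S_{b_1}$ contains every $\tau_a$. By Frobenius reciprocity and \eqref{vanY}, the cohomology vanishes for $i>2n'-d$. The trace formula and Deligne's bound on weights \cite{De} now give
\begin{equation}\label{growth}
|S_\nu|\leq C\,q^{\nu(n'-d/2)}.
\end{equation}
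Here $C$ may depend on all the data except $\nu$.

\textbf{The number of eigenvalues.} Fix a nontrivial additive character $\psi$ of $\F_q$, with quadratic Gauss sum $\gamma$. Let $\psi_\nu$ be its composition with the trace from $\F_{q^\nu}$. Let $g\in\F_{q^\nu}[T]$ be monic and square-free of degree $a$. By Pellet's formula, $(-1)^a\mu(g)$ is the quadratic character of the discriminant of the trace form of $\F_{q^\nu}[T]/(g)$. With the Hasse--Davenport relation this gives
\[
(-\gamma)^{\nu a}\mu(g)=\sum_{y\bmod g}\psi_\nu(\tr y^2).
\]
Here $\tr y^2$ is the coefficient of $T^{a-1}$ in the remainder of $g'y^2$ modulo $g$.

For each $i$ with $a_i>0$, introduce polynomial unknowns subject to
\[
L_i(x)=gf_1,\qquad f_2g+f_3g'=1,\qquad g'y^2=f_4g+f_5.
\]
Here $g$ is monic of degree $a_i$, and $y,f_2,f_3,f_5$ have degree less than $a_i$. Given $x,g,y$, there is exactly one solution if $g$ is a square-free divisor of $L_i(x)$, and none otherwise. The number of scalar unknowns plus the number of scalar equations is at most $13n+O(1)$ for each $i$, and at most $6n+O(1)$ for $\mathcal Y$. All the equations have degree at most $3$.

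Detect each equation by an additive character. Then, up to the $\nu$th power of a constant, $S_\nu$ is the complete exponential sum of a polynomial of degree at most $4$ in $N\leq19rn+O(1)$ variables. Bombieri \cite{Bo} proved that for a polynomial of degree $e$ in $N$ variables, the L-function of these sums has at most $(4e+5)^N$ zeros and poles. Hence
\[
S_\nu=\sum_jc_j\alpha_j^\nu,
\]
with distinct $\alpha_j$ and nonzero integers $c_j$ such that $\sum|c_j|\leq21^N$. By \eqref{growth}, every $|\alpha_j|\leq q^{n'-d/2}$. Now take $\nu=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We may assume $n$ is large. Keep $d,m,P_1$ as in \S\ref{secmob}, and put
\[
\Lambda^\sharp=-\sum_{a<2m}aM_a.
\]

\textbf{Replacing $\Lambda$ by $\Lambda^\sharp$.} At the polynomials $L_i(x)$, both functions are $O(q^{\epsilon n})$. This includes $L_i(x)=0$, since $\Lambda^\sharp(0)=q$. If $x$ is in a class which is not generic, then for some $p\in\mathcal V$ the value $B(p,x)$ lies in one of at most three residue classes modulo $P_1$. By Lemma \ref{plane} there are $O(q^{(1+\epsilon)n}/|P_1|)$ such $x$.

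The remaining solutions in $T^n\Bx$ form $O(|P_1|^3)$ generic classes. On these, expand $\prod\Lambda(L_i(x))-\prod\Lambda^\sharp(L_i(x))$ by \eqref{vonM}. Every term has $\max a_i\geq2m$, so Proposition \ref{mobius} applies. Our hypothesis on $q$ gives $21^{19rn}\ll q^{d/10}$. The total error from the replacement is therefore
\[
\ll q^{\epsilon n}\big(q^{n-d/10}+q^{3d/10}\,q^{d/10}\,q^{n-d/2}\big)\ll q^{(1-\delta)n}.
\]

\textbf{The main term.} Expand $\prod\Lambda^\sharp(L_i(x))$ as a sum over square-free $g_i\mid L_i(x)$ of degree less than $2m$. There are $O(q^{2rm})$ tuples $(g_i)$, each with least common multiple of norm at most $q^{2rm}$. Apply Proposition \ref{typeI} to each. Since $14rm\leq n/3$, the errors total $O(q^{(5/6+\epsilon)n})$. The main terms add up to $q^2\sigma_\infty(X_D(k_\infty)\cap T^n\Bx)$ times
\begin{equation}\label{trunc}
\sum_{a_1,\dots,a_r<2m}\ \prod_i(-a_i)\,Z_{a_1,\dots,a_r},
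\end{equation}
where the $Z_{a_1,\dots,a_r}$ are the coefficients of the power series
\[
Z(z)=\prod_PZ_P(z),\qquad Z_P(z)=\int_{X_D(\Oo_P)}\prod_{i=1}^r\big(1-z_i^{\deg P}\,1_{P\mid L_i(x)}\big)\,d\sigma_P.
\]
Put
\[
J_P(z)=Z_P(z)\Big(1-\frac{\eta(P)}{|P|}\Big)\prod_i\Big(1-\frac{z_i^{\deg P}}{|P|}\Big)^{-1}.
\]
On the polydisc $|z_i|\leq q^{1/(4r)}$, Lemma \ref{local} gives $J_P=1+O(|P|^{-3/2})$ for $P\nmid N_0D$, and $J_P=O(1)$ for all $P$. So $J=\prod J_P$ is holomorphic and $O(q^{\epsilon n})$ there. Writing $L(1,\eta)$ for the L-value without its factor at infinity, we have
\[
Z(z)=L(1,\eta)\,J(z)\prod_i(1-z_i).
\]
By Lemma \ref{lindelof} and Cauchy's estimate, $Z_{a_1,\dots,a_r}\ll q^{\epsilon n-\sum a_i/(4r)}$. So we may extend \eqref{trunc} to all $a_i$, at the cost of $O(q^{\epsilon n-3d})$. The complete sum is
\[
(-1)^r\partial_1\cdots\partial_rZ(1,\dots,1)=L(1,\eta)J(1,\dots,1)=\Sg(D).
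\]
The measure at infinity is $O(q^n)$ by Lemma \ref{local}(a), so the theorem follows. \qed

\begin{proof}[Proof of Corollaries \ref{corLG} and \ref{corLS}]
Let $D$ be locally soluble. By Lemma \ref{local}, $J_P(1,\dots,1)$ is $1+O(|P|^{-2})$ for $P\nmid N_0D$, and is $1+O(|P|^{-1})$ in general. For each fixed $P$ it takes finitely many values as $D$ varies. With Lemma \ref{lindelof} this gives $\Sg(D)\gg|D|^{-\epsilon}$.

By Lemma \ref{plane}, the $x$ for which some $L_i(x)$ is a unit times a proper prime power contribute $O(q^{(1/2+\epsilon)n})$. So there are solutions in $T^n\Bx$ with every $L_i(x)$ irreducible, as soon as $n$ is large and the measure at infinity is $\gg q^n$.

For Corollary \ref{corLG}, note that $k_\infty^\times$ has finitely many square classes. So $X_D(k_\infty)$ has a point with $\|x\|_\infty\asymp|D|^{1/2}$. Take $\Bx=\Oo_\infty^3$ and a suitable $n=\frac12\deg D+O(1)$. By scaling and Lemma \ref{local}(a), the measure is $\gg q^n$.

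For Corollary \ref{corLS}, consider any curve in $X_D$. It has finitely many points at infinity. Let $\Bx$ be a small neighbourhood of a nonzero isotropic vector in $\Oo_\infty^3$ which points in none of those directions. For large $n$ the set $T^n\Bx$ misses the curve. Since $T^{-2n}D\to0$, Lemma \ref{local}(a) shows that the measure is $\gg q^n$.
\end{proof}

\section{An Example}\label{secex}

Let $Q=x_1^2+x_2^2+x_3^2$ and $L_i=x_i$. Then \eqref{star} says exactly that $D$ is not a constant times a square. Let $\chi_P$ be the quadratic character modulo $P$. By inclusion and exclusion, the number of solutions modulo $P$ with $x_1x_2x_3\not\equiv0$ is
\[
N_P=\begin{cases}|P|^2+(\chi_P(-D)-3)|P|+3\big(1+\chi_P(-1)+\chi_P(D)\big)&\text{if }P\nmid D,\\[2pt](|P|-1)\big(|P|-2-3\chi_P(-1)\big)&\text{if }P\mid D.\end{cases}
\]
Hence
\[
\Sg(D)=\prod_P\frac{|P|\,N_P}{(|P|-1)^3}.
\]
When $|P|=5$ and $P\mid D$ the factor vanishes, which mirrors the condition $5\nmid n$ over $\mathbb Z$. For our $q$ every factor is positive.

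Take $n=\lceil\frac12\deg D\rceil$ and $\Bx=\Oo_\infty^3$. The reduction of $Q(x)=T^{-2n}D$ modulo $T^{-1}$ has at least $q^2-q$ smooth points. So the measure at infinity is at least $(1-1/q)q^n$, and the argument at the end of \S\ref{secproof} proves Corollary \ref{cor3}.

The hypothesis on $D$ in that corollary cannot be dropped. Let $-c\in\F_q$ be a non-square, and let $A$ be reducible of odd degree $n$. Suppose that
\[
x_1^2+x_2^2+x_3^2=cA^2
\]
with the $x_i$ irreducible of degree at most $n$. A common factor of the $x_i$ would make them, and then $A$, constant multiples of a single prime. So $[x_1:x_2:x_3:A]$ is a morphism of degree $n$ from $\mathbb P^1$ to a quadric surface over $\F_q$ of non-square discriminant. Frobenius exchanges the two rulings of this surface. The morphism therefore has bidegree $(a,a)$ for some $a$, and $n=2a$, which is a contradiction.

\begin{thebibliography}{99}
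\bibitem{AT} S.~A. Altu\u{g} and J. Tsimerman, \emph{Metaplectic Ramanujan conjecture over function fields with applications to quadratic forms}, Int. Math. Res. Not. (2014).
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BB} V. Blomer and J. Br\"udern, \emph{A three squares theorem with almost primes}, Bull. London Math. Soc. 37 (2005).
\bibitem{Bo} E. Bombieri, \emph{On exponential sums in finite fields, II}, Invent. Math. 47 (1978), 29--39.
\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010).
\bibitem{Car} M. Car, \emph{Sommes de carr\'es de polyn\^omes irr\'eductibles dans $\F_q[X]$}, Acta Arith. 44 (1984).
\bibitem{CW} C.-Y. Chuang and F.-T. Wei, \emph{Waldspurger formula over function fields}, Trans. Amer. Math. Soc. 371 (2019); arXiv:1611.02601.
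\bibitem{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de mesures alg\'ebriques}, Compos. Math. 141 (2005).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Dr} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.
\bibitem{DSP} W. Duke and R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. 99 (1990).
\bibitem{GWX} H. Gou, V.~Y. Wang and M.~W. Xu, \emph{Landau's problems through ratios of L-functions}, arXiv:2611.18825.
\bibitem{Gr} B. Green, \emph{Quadratic forms in 8 prime variables}, arXiv:2108.10401.
\bibitem{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
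\bibitem{HL} M. Hase-Liu, \emph{The asymptotic in Waring's problem over function fields beyond twice the degree}, arXiv:2609.11888.
\bibitem{HM} D. Hast and V. Matei, \emph{Higher moments of arithmetic functions in short intervals: a geometric perspective}, Int. Math. Res. Not. (2019).
\bibitem{Hua} L.-K. Hua, \emph{Some results in the additive prime number theory}, Quart. J. Math. 9 (1938).
\bibitem{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{LL} J. Li and J. Liu, \emph{Anisotropic quadratic equations in three variables}, arXiv:2501.15033.
\bibitem{LS} J. Liu and P. Sarnak, \emph{Integral points on quadrics in three variables whose coordinates have few prime factors}, Israel J. Math. 178 (2010).
\bibitem{Mu} D. Mumford, \emph{Tata Lectures on Theta II}, Birkh\"auser, 1984.
\bibitem{Sa} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).
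\bibitem{SS1} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. 196 (2022).
\bibitem{SS2} W. Sawin and M. Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. 229 (2022).
\bibitem{SSZ} Y.-F. She, Y.-C. Sun and G.-L. Zhou, \emph{Representations of positive integers by three almost-prime squares}, arXiv:2606.04744.
\bibitem{We} A. Weil, \emph{Adeles and Algebraic Groups}, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
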